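\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{defi}{Definition}[section]
\newtheorem{lem}[defi]{Lemma}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{pro}[defi]{Proposition}
\newtheorem{rem}[defi]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Mb}{\overline{M}}

\title[Self-similar spirals for cold gravitational collapse]
{Self-similar spirals for cold gravitational collapse:\\
the Fillmore--Goldreich--Bertschinger solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the self-similar secondary infall solutions of the
three-dimensional gravitational Vlasov--Poisson system exist. These cold,
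spherically symmetric solutions are carried by an infinite spiral in phase
space. They were computed numerically by Fillmore and Goldreich in 1984 and by
Bertschinger in 1985 and, as far as we know, no existence proof was available.
We cover the whole range $0<\epsilon\le1$ of the model, with no smallness
assumption. We also find the central cusp of every such solution. The mass in a
small ball of radius $r$ is asymptotic to a constant multiple of
$r^{3/(1+3\epsilon)}$ if $\epsilon>2/3$, of $r\log(1/r)$ if $\epsilon=2/3$, and
of $r(\log(1/r))^{-1/3}$ if $\epsilon<2/3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The distribution $f$ of collisionless self-gravitating matter obeys the
Vlasov--Poisson system
\begin{equation}\label{VP}
\left\{
\begin{array}{ll}
\partial_tf+v\cdot\nabla_xf-\nabla\phi\cdot\nabla_vf=0,
 & \text{in }(0,\infty)\times\R^3\times\R^3,\\[2pt]
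\Delta\phi=4\pi\rho,\quad \rho=\int f\,dv,
 & \text{in }(0,\infty)\times\R^3.
\end{array}\right.
\end{equation}
Smooth compactly supported data give global smooth solutions \cite{LP,Pf}.
Dark matter, however, is modeled by \emph{cold} data, which have a single
velocity at each point. Such matter moves as a pressureless fluid until
trajectories cross, and then it folds into several streams. If the data are
spherically symmetric with radial velocity, the matter consists of concentric
shells. The radius $X(t,a)$ of the shell with label $a$ satisfies
\begin{equation}\label{Newton}
\partial_t^2X=-\frac{m(t,X)}{X^2},
\end{equation}
where $m(t,x)$ is the mass in the ball of radius $x$. A shell that reaches the
center passes through it and keeps its energy.

Fillmore and Goldreich \cite{FG} and Bertschinger \cite{Be} found self-similar
solutions of \eqref{Newton} in which a bound halo grows in an expanding
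universe. These solutions have become the reference model for the formation of
dark matter halos. Their existence has rested on numerical integration, and the
exponent of their central cusp on a formal adiabatic argument. The aim of this
paper is to prove that they exist and to determine the cusp.

\subsection{Main result}

Let $\mu>2/3$ and $\nu=3\mu-2$. We look for solutions of the form
\[
X(t,a)=a^\mu\lambda(t/a),\qquad m(t,x)=t^\nu M(x/t^\mu),
\]
where the shells with label less than $a$ have total mass $Aa^\nu$. Each shell
follows a Kepler orbit up to the time $t=a$. For $s=t/a\ge1$ and $0<r\le 1$,
equation \eqref{Newton} becomes
\begin{align}
&\lambda''(s)=-\frac{s^\nu M(s^{-\mu}\lambda(s))}{\lambda(s)^2},\qquad
\lambda(1)=1,\quad\lambda'(1)=-h,\label{FG1}\\
&M(r)=A\nu\int_1^\infty\one_{\{\lambda(s)<rs^\mu\}}\,s^{-\nu-1}\,ds.\label{FG2}
\end{align}
The behavior at the zeros of $\lambda$ is specified in Definition
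\ref{def-sol}. We consider two families of parameters:
\begin{itemize}
\item[(C)] $A=\pi^2/8$, $h=0$ and $\mu=\frac23+\frac2{9\epsilon}$, with
$0<\epsilon\le1$;
\item[(P)] $\mu\ge1$, $A>0$ and $0\le h<\nu$.
\end{itemize}
Family (C) is the cosmological problem of \cite{FG}. It describes an
Einstein--de Sitter universe with a relative mass excess
$\delta m/m\propto m^{-\epsilon}$, and $t=a$ is the turnaround time of the
shell. The endpoint $\epsilon=1$ is Bertschinger's problem \cite{Be}. Family (P)
contains the collapse of every cloud of density $c|x|^{-2/\mu}$, $\mu\geq 1$,
that is at rest or has a scale-invariant inward velocity. For $\mu=7/6$ this is
the profile $|x|^{-12/7}$ that a generic smooth spherical dust cloud has at its
first singular time \cite{Pe}.

We write $g_1\sim g_2$ if $g_1/g_2\to1$.

\begin{theo}\label{th-main}
Let $(\mu,A,h)$ satisfy \textnormal{(C)} or \textnormal{(P)}. Then
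\eqref{FG1}--\eqref{FG2} has a solution. Moreover, every solution has the
following properties.
\begin{enumerate}
\item[(i)] The zeros of $\lambda$ form a sequence $s_0<s_1<\dots\to\infty$.
There are radii $1=Y_0>Y_1>\dots\to0$ such that $M$ is $C^1$ on each interval
$(Y_{n+1},Y_n)$, where exactly $2n+1$ streams are present. For $n\ge1$ there is
a caustic at $Y_n$: $M'(r)\sim C_n(Y_n-r)^{-1/2}$ as $r\uparrow Y_n$, with
$C_n>0$.
\item[(ii)] There is $c_*\in(0,\infty)$ such that, as $r\to0$,
\[
M(r)\sim
\begin{cases}
c_*\,r^{3-2/\mu},&\mu<1,\\
c_*\,r\log(1/r),&\mu=1,\\
c_*\,r\,(\log(1/r))^{-1/3},&\mu>1.
\end{cases}
\]
\item[(iii)] There is $\Lambda\in(0,\infty)$ such that, as $n\to\infty$,
\[
\max_{[s_{n-1},s_n]}\lambda\sim
\begin{cases}
\Lambda,&\mu<1,\\
\Lambda\,(\log s_n)^{-1/2},&\mu=1,\\
\Lambda\,s_n^{1-\mu}(\log s_n)^{1/6},&\mu>1.
\end{cases}
\]
\end{enumerate}
\end{theo}

In family (C) the three cases are $\epsilon>2/3$, $\epsilon=2/3$ and
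$\epsilon<2/3$, and $3-2/\mu=3/(1+3\epsilon)$. For $\epsilon=1$ we obtain
Bertschinger's law, a mean density proportional to $r^{-9/4}$. The constant
$c_*$ is computed in Section \ref{sec-cusp} in terms of an adiabatic invariant
or of the mass flux through the center. Theorem \ref{th-phys} turns the profiles
into solutions of \eqref{VP}.

We do not prove that the solution is unique, which is why (i)--(iii) are
established for all solutions. We make no claim about stability; simulations
suggest that the spiral is unstable \cite{HW}.

\subsection{Self-similar infall in cosmology}

The infall model goes back to Gunn and Gott \cite{GG}. The system
\eqref{FG1}--\eqref{FG2} is due to \cite{FG,Be}; see \cite{STW} for a detailed
derivation. Fillmore and Goldreich assumed that the potential is a power law and
that the radial action is conserved. They predicted a density
$r^{-9\epsilon/(1+3\epsilon)}$ for $\epsilon>2/3$ and $r^{-2}$ for
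$\epsilon<2/3$, as well as the powers of $s_n$ in (iii). Henriksen and Widrow
\cite{HW} formally identified the core for $\mu<1$ with a stationary state whose
phase-space density is the square root of the binding energy. Models with
angular momentum or without spherical symmetry were computed in \cite{STW,LD}.

Theorem \ref{th-main} confirms the predicted exponents, and it shows that the
pure law $r^{-2}$ never holds. The factor $(\log(1/r))^{-1/3}$ was derived
formally by Gurevich and Zybin \cite{GZ} for the collapse of a smooth spherical
cloud. The critical case $\mu=1$ is usually described by an inverse-square
density, see for instance \cite{LHM}. We have not found the law $r\log(1/r)$ in
the literature.

\subsection{Cold kinetic solutions and spirals in fluids}

In one space dimension, Zheng and Majda \cite{ZM} constructed global weak
solutions of the Vlasov--Poisson system with measure data. In three dimensions,
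Rein and Taegert \cite{RT} approximated dust collapse by smooth solutions of
\eqref{VP} up to times close to the singularity. A general framework for
superpositions of cold streams is developed in \cite{BEH}. Rendall and
Vel\'azquez \cite{RV} built dust-like self-similar solutions of the massless
Einstein--Vlasov system, and Guo, Had\v zi\'c and Jang \cite{GHJ} constructed the
Larson--Penston collapse of a gas. To our knowledge, none of these works treats
a halo with infinitely many streams that cross a singular center.

The closest rigorous constructions come from incompressible fluids. Elling
\cite{El} introduced coordinates adapted to the pseudo-streamlines to obtain
algebraic spirals for the Euler equations. Shao, Wei and Zhang \cite{SWZ}
obtained spiral vortex sheets with a high rotational symmetry. Garc\'ia and
G\'omez-Serrano \cite{GGS} carried the adapted coordinates over to the
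generalized SQG equations, where the equation for the stream function is a
nonlocal integral equation. Large homogeneous data for the Euler equations were
treated recently in \cite{Ch,HQSZ}.

\subsection{Main ideas of the proof}

We use the language of \cite{GGS}. There, along the pseudo-streamlines, the
transport equation can be integrated, and the transported scalar is a power of
the area that remains to be swept. This leaves one nonlocal equation for the
potential, which is then compared with a singular stationary power law. A similar
structure appears in the phase plane of \eqref{Newton}. For cold data there is only
one pseudo-streamline to follow, and the resulting equation is the one used in
\cite{FG,Be}.

In \cite{GGS} the solution is a small perturbation of the power law, and it is
found with the Implicit Function theorem and the Mellin transform. Here there is
no small parameter, the force is not Lipschitz at any caustic, and the velocity
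is infinite at the center. Three arguments take the place of the linearization.

First, we show that the map from a mass profile to the mass of its
pseudo-streamline preserves a compact convex set. This map is the iteration used
in the numerical work. The first fall of a shell already gives enough mass to
keep the force attractive, and the friction in self-similar variables prevents
the shell from escaping. Schauder's theorem then gives a solution.

Second, we prove that the area $J$ enclosed by a turn of the spiral decays at an
exact exponential rate. This is the adiabatic invariance assumed in \cite{FG}.
The force is too rough for the usual averaging theorems. We use instead that the
monotonicity of $M$ makes the period a function of bounded variation. It follows
that the spiral, averaged over its turns, has a phase-space density proportional
to $J^{-\theta}$, with $\theta=(1-\mu)/(2\mu-1)$.

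Third, the sign of $\theta$ decides the cusp. If $\theta>0$, the averaged mass is
a monotone and sublinear function of the force, and comparison with power laws
determines its limit. If $\theta\le0$, we derive an asymptotic differential
equation for the potential, and this produces the logarithms.

\subsection{Organization of the paper}

Section \ref{sec-ss} introduces the adapted coordinates and the set of profiles.
Section \ref{sec-orbit} constructs the pseudo-streamline of a given profile and
proves the area law. Existence is proved in Section \ref{sec-exist}. Section
\ref{sec-av} averages the mass over the turns, and Section \ref{sec-cusp} derives
the cusp. Section \ref{sec-phys} returns to \eqref{VP}. Appendix \ref{ap-power}
contains a computation for power laws.

\section{Self-similar solutions}\label{sec-ss}

In this section we write the problem along the pseudo-streamline and find a
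compact set that contains the mass profiles of all solutions. From now on
$(\mu,A,h)$ satisfies (C) or (P), and
\[
\gamma=2\mu-1,\quad k=\mu(\mu-1),\quad V=\mu+h,\quad
b=\frac\nu\mu=3-\frac2\mu,\quad \alpha=\frac{\nu}{2\gamma},\quad\theta=1-2\alpha.
\]
Since $\mu+\nu=2\gamma$, we have
\begin{equation}\label{params}
V<2\gamma,\qquad 0<\alpha<1,\qquad\alpha(1+b)=b.
\end{equation}
In Sections \ref{sec-ss}--\ref{sec-exist} the positive constants $c$ and $C$
depend only on $(\mu,A,h)$. Afterwards they may also depend on the solution.

\subsection{Adapted coordinates}

Describe a shell by $r=X/t^\mu$ and $p=t\partial_tr$. In the time $\log t$,
equation \eqref{Newton} is the flow of the \emph{pseudo-velocity}
\[
Q(r,p)=(p,\,-\gamma p-F(r)),\qquad F(r):=\frac{M(r)}{r^2}+kr.
\]
The mass of a self-similar solution in the $(r,p)$ plane is $t^\nu G$ for a fixed
measure $G$, and the Vlasov equation reads $\operatorname{div}(QG)+\nu G=0$. Take
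as coordinates the time $\tau$ along a pseudo-streamline and a label $\xi$ of that
curve. Then $Q=\partial_\tau$, and the equation is solved by
\[
G=e^{-\nu\tau}\,d\tau\,\Omega(d\xi)
\]
for any measure $\Omega$. Since $\operatorname{div}Q=-\gamma$, the area element
is proportional to $e^{-\gamma\tau}$. For smooth $\Omega$, the density of $G$
along a pseudo-streamline is therefore proportional to
$(e^{-\gamma\tau})^{-\theta}$. This is the analogue of the explicit solution of
the transport equation in \cite{GGS}. For cold data $\Omega$ is a Dirac mass, and
we recover this power law on average in Section \ref{sec-av}. This paragraph is
only motivation and is not used in the proofs.

\subsection{The equation in the new coordinates}

Set $R(\tau)=e^{-\mu\tau}\lambda(e^\tau)$. Then \eqref{FG1}--\eqref{FG2} is
equivalent to
\begin{align}
&R''+\gamma R'+F(R)=0,\qquad R(0)=1,\quad R'(0)=-V,\label{ODE}\\
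&M(r)=A\nu\int_0^\infty\one_{\{R(\tau)<r\}}\,e^{-\nu\tau}\,d\tau.\label{mass}
\end{align}
Define
\[
U(r)=-\int_r^1F(z)\,dz,\qquad E=\tfrac12R'^2+U(R).
\]
Where $R>0$ we have $E'=-\gamma R'^2$.

\begin{defi}\label{def-sol}
A solution is a pair of continuous functions $R:[0,\infty)\to[0,1]$ and
$M:(0,1]\to[0,A]$ such that:
\begin{enumerate}
\item[(a)] $R(\tau)<1$ for $\tau>0$, and the zero set of $R$ is locally finite;
\item[(b)] $R$ is $C^2$ and satisfies \eqref{ODE} away from its zeros, and $E$
extends continuously across them;
\item[(c)] \eqref{mass} holds for $0<r\le1$.
\end{enumerate}
\end{defi}

Condition (a) says that the shells do not return to the self-similar radius
$r=1$, so that the outer shells move on Kepler orbits. The continuity of $E$ is
the conservation of energy at the center. Indeed, $|R'|\le CR^{-1/2}$, so
$RR'\to0$ at a zero, and $E$ differs from $s^{2-2\mu}$ times the physical energy
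by a continuous term.

\subsection{The set of profiles}

The first fall of a shell gives a lower bound for the mass, whatever the force is.

\begin{lem}\label{lem-first}
There are $c_0,c_1\in(0,A]$, with $c_0=1/5$ if $\mu<1$, such that the following
holds. Let $M:(0,1]\to[0,A]$ be nondecreasing and let $R:[0,\infty)\to[0,1]$ be
continuous. Suppose that $R$ is a $W^{2,\infty}_{\rm loc}$ solution of \eqref{ODE}
on the maximal interval $[0,\sigma_0)$ on which it is positive. Let
$\widetilde M$ be the right-hand side of \eqref{mass}. Then
$\widetilde M(r)\ge c_0r^{b+3/2}$. If in addition $M(r)\ge c_0r^{b+3/2}$ for all
$r$, then $\widetilde M(r)\ge c_1r^{3/2}$.
\end{lem}

\begin{proof}
By \eqref{FG1}, $\lambda$ is concave and nonincreasing on $[1,e^{\sigma_0})$.
Hence $R(\tau)\le e^{-\mu\tau}$, and $R$ decreases strictly from $1$ to $0$ on
$[0,\sigma_0)$, whether or not $\sigma_0$ is finite. Since $E$ is nonincreasing,
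\[
R'^2\le V^2+k_++2A\Big(\frac1R-1\Big)\le\frac{B^2}{R},\qquad
B^2:=\max\{2A,\,V^2+k_+\}.
\]
Let $\tau(r)<\sigma_0$ be the time at which $R=r$. It follows that
$\sigma_0-\tau(r)\ge\frac2{3B}r^{3/2}$. Using the concavity of
$x\mapsto1-e^{-x}$, we get
\begin{equation}\label{first}
\widetilde M(r)\ge A\big(1-e^{-2\nu/(3B)}\big)\,e^{-\nu\tau(r)}\,r^{3/2}.
\end{equation}
As $r\le e^{-\mu\tau(r)}$, we have $e^{-\nu\tau(r)}\ge r^b$, and the first bound
follows. If $\mu<1$ we are in case (C), so $A>1$, $B=\pi/2$ and $\nu\ge2/3$.
Then $2\nu/(3B)\ge8/(9\pi)>1/4$, and $1-e^{-1/4}>1/5$.

Now assume $M\ge c_0r^{b+3/2}$, and suppose that $\lambda>0$ on $[1,2]$. If
$\lambda(2)\le1/2$, concavity gives $\lambda'(2)\le-1/2$. Otherwise
$\lambda''\le-M(2^{-\mu-1})\le-c$ on $[1,2]$. In both cases $\lambda'(2)\le-c$.
Therefore $\sigma_0\le C$, and \eqref{first} gives the second bound.
\end{proof}

We identify functions that agree almost everywhere and define
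\[
\cK=\Big\{M:(0,1]\to\R\ \text{nondecreasing},\quad
\max\{c_0r^{b+3/2},\,c_1r^{3/2}\}\le M(r)\le A\Big\}.
\]
This set is convex and contains the constant $A$. It is compact in $L^1(0,1)$ by
Helly's theorem.

\begin{lem}\label{lem-force}
If $M\in\cK$, then $r^5F(r)$ is nondecreasing and
\begin{equation}\label{Fbounds}
c\,r^{-1/2}\le\frac{M(r)}{2r^2}\le F(r)\le C\,\frac{M(r)}{r^2}.
\end{equation}
\end{lem}

\begin{proof}
The outer inequalities follow from $M\ge c_1r^{3/2}\geq c_1r^3$. The rest is
clear if $k\ge0$. If $k<0$, then $8/9\le\mu<1$, so $|k|\le8/81$ and $b+3/2<3$.
Hence $M\ge r^3/5\ge2|k|r^3$, which gives the middle inequality. Moreover, in the
sense of measures,
\[
d(r^5F)=d(r^3M+kr^6)\ge(3r^2M-6|k|r^5)\,dr\ge0.\qedhere
\]
\end{proof}

\section{The pseudo-streamline of a given profile}\label{sec-orbit}

In this section $M\in\cK$ is fixed and may be discontinuous. We solve
\eqref{ODE} and find the rate at which the spiral contracts.

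\subsection{Construction of the spiral}

On a time interval where $R$ is monotone we regard the energy as a function
$\cE$ of the radius. With $w=\sqrt{2(\cE-U)_+}$, it satisfies one of the equations
\begin{align}
\cE(r)&=\cE_*-\gamma\int_r^1w(z)\,dz\qquad\text{(inward leg)},\label{in}\\
\cE(r)&=\cE_*-\gamma\int_0^rw(z)\,dz\qquad\text{(outward leg)}.\label{out}
\end{align}

\begin{lem}\label{lem-leg}
For every $\cE_*\in\R$, each of \eqref{in} and \eqref{out} has a unique solution
$\cE\in C([0,1])$. The solutions for two profiles in $\cK$ and two values of
$\cE_*$ satisfy
\begin{equation}\label{stab}
\|\cE_1-\cE_2\|_{L^\infty}\le|\cE_{*,1}-\cE_{*,2}|
+\gamma\int_0^1\sqrt{2|U_1-U_2|}\,dz.
\end{equation}
Uniqueness also holds on any subinterval that contains the starting point.
\end{lem}

\begin{proof}
Since $\cE\le\cE_*$ and $|U|\le C/r$, the integrand is bounded by a multiple of
$r^{-1/2}$. Carath\'eodory's theorem gives existence. In the direction of
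integration, the derivative of $|\cE_1-\cE_2|$ is
$-\gamma\operatorname{sgn}(\cE_1-\cE_2)(w_1-w_2)$. This is at most
$\gamma\sqrt{2|U_1-U_2|}$, because $x\mapsto\sqrt{x_+}$ is nondecreasing and
$|\sqrt{x_+}-\sqrt{y_+}|\le\sqrt{|x-y|}$. Integration gives \eqref{stab} and
uniqueness.
\end{proof}

We now join the legs. Put $Y_0=1$ and start with the inward leg with
$\cE_*=V^2/2$. After an inward leg, take the outward leg whose $\cE_*$ is the
value $\cE(0)$ just reached, and follow it up to the radius $Y_{n+1}$ where $w$
vanishes. Then take the inward leg with $\cE_*=U(Y_{n+1})$, which has
$\cE\equiv\cE_*$ on $[Y_{n+1},1]$. We call $Y_{n+1}$ the \emph{top} of these two
legs. The top of the first leg is $Y_0$.

\begin{pro}\label{pro-spiral}
This procedure continues indefinitely, and $1=Y_0>Y_1>\dots\to0$. On a leg with
top $Y$,
\begin{equation}\label{wlow}
w(r)\ge c\sqrt{Y-r},\qquad0<r<Y.
\end{equation}
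\end{pro}

\begin{proof}
By \eqref{Fbounds}, $F\ge f_0$ for a constant $f_0>0$. On an inward leg let
$u=\cE-U$. Then $u(Y)\ge0$ and $-u'=F-\gamma\sqrt{2u_+}$. The right-hand side is
at least $f_0/2$ wherever $u\le f_0^2/(8\gamma^2)$. Thus
\[
u(r)\ge\min\Big\{\frac{f_0}{2}(Y-r),\ \frac{f_0^2}{8\gamma^2}\Big\},
\]
which gives \eqref{wlow}, and also $\cE(0)>U(0^+)$.

On the next outward leg, $\cE-U$ is therefore positive near $0$, and it is
strictly decreasing. If it vanishes at $Y'$, then
$\cE(r)-U(r)\ge U(Y')-U(r)\ge f_0(Y'-r)$ for $r<Y'$, which is \eqref{wlow}.

We claim that on the first outward leg it vanishes at some $Y_1<1$. Suppose
instead that the speed $w_{\rm out}$ of that leg is positive on $(0,1)$. Let
$w_{\rm in}$ be the speed on the first inward leg. Then
\[
w_{\rm in}'=\gamma-\frac{F}{w_{\rm in}}\le\gamma,\qquad
w_{\rm out}'=-\gamma-\frac F{w_{\rm out}}\le-\gamma.
\]
Hence $w_{\rm in}(r)\ge V-\gamma(1-r)$ and $w_{\rm out}(r)\ge\gamma(1-r)$. The
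energy starts at $V^2/2$ and returns to $r=1$ with a value at least $U(1)=0$, so
\[
\frac{V^2}2\ge\gamma\int_0^1(w_{\rm in}+w_{\rm out})\,dr\ge\gamma V.
\]
This contradicts \eqref{params}.

For $n\ge1$, the inward leg from $Y_n$ loses an energy at least $cY_n^{3/2}$, by
\eqref{wlow}. So the next outward leg turns at some $Y_{n+1}<Y_n$, and
$U(Y_n)-U(Y_{n+1})\ge cY_n^{3/2}$. Since $U$ is bounded away from the origin,
$Y_n\to0$.
\end{proof}

We parametrize the legs by $d\tau=|dr|/w$. By \eqref{wlow}, each takes a finite
time. Let $\sigma_0<\sigma_1<\dots$ be the times of arrival at the center. We
obtain a function $R$ on $[0,\sup_n\sigma_n)$ that solves \eqref{ODE} in
$W^{2,\infty}_{\rm loc}$ away from the $\sigma_n$ and has continuous energy. We
call it the \emph{orbit} of $M$. For $n\ge1$, the \emph{$n$-th turn} is the
interval $(\sigma_{n-1},\sigma_n)$, which consists of the two legs with top
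$Y_n$. Turn $0$ is $(0,\sigma_0)$.

\subsection{Action and period}

For $0<r,Y\le1$ we define the quantities of the motion without friction:
\[
p_Y(z)=\sqrt{2(U(Y)-U(z))_+},\qquad J(r,Y)=\int_0^rp_Y\,dz,\qquad
T(r,Y)=\int_0^{\min\{r,Y\}}\frac{dz}{p_Y}.
\]
We write $J(Y)=J(Y,Y)$ and $T(Y)=T(Y,Y)$. Up to a factor, these are the area
enclosed by an energy level and its period. By Fubini's theorem,
\begin{equation}\label{dJ}
J(r,Y)=\int_0^YT(r,Z)\,dU(Z),\qquad dJ=T\,dU.
\end{equation}

\begin{lem}\label{lem-JT}
The function $T$ has bounded variation on $(0,1]$, and
\begin{gather}
cY^{5/4}\le c\sqrt{YM(Y/2)}\le J(Y)\le C\sqrt{YM(Y)},\label{Jb}\\
T(Y)\le CY^{3/4},\qquad T(r,Y)\le T(Y)\min\{1,r/Y\}.\label{Tb}
\end{gather}
\end{lem}

\begin{proof}
By \eqref{Fbounds}, we have $p_Y(z)^2\le CM(Y)/z$ for $z<Y$, and
$p_Y(z)^2\ge M(Y/2)/Y$ for $z<Y/2$. This gives \eqref{Jb}. Also
$p_Y(z)^2\ge cY^{-1/2}(Y-z)$, which gives the bound on $T(Y)$. The bound on
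$T(r,Y)$ holds because $1/p_Y$ increases on $(0,Y)$. Finally, a change of
variables gives
\[
T(Y)=Y^3g(Y),\qquad
g(Y)=\int_0^1\Big(2\int_x^1(Yy)^5F(Yy)\,\frac{dy}{y^5}\Big)^{-1/2}dx.
\]
By Lemma \ref{lem-force}, $g$ is nonincreasing. Hence
$T(Y)-3\int_0^YT(Z)\,dZ/Z$ is nonincreasing. By \eqref{Tb}, this writes $T$ as
the sum of two bounded monotone functions.
\end{proof}

\subsection{The area law}

Let $J_n=J(Y_n)$ and $\Delta_n=U(Y_n)-U(Y_{n+1})$.

\begin{pro}\label{pro-area}
As $n\to\infty$, we have $w/p_{Y_n}\to1$ uniformly on both legs of the $n$-th
turn, and
\[
\sigma_n-\sigma_{n-1}\to0,\qquad J_{n+1}\sim J_n,\qquad\Delta_n\sim2\gamma J_n.
\]
Moreover, the limit
\begin{equation}\label{I}
I=\lim_{n\to\infty}e^{\gamma\sigma_n}J_n
\end{equation}
exists and lies in $(0,\infty)$. In particular $\sigma_n\to\infty$, so the orbit
is defined for all $\tau\ge0$.
\end{pro}

\begin{proof}
Consider a leg with top $Y=Y_n$, $n\ge1$. On it,
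$|w(r)^2-p_Y(r)^2|=2\gamma\int_r^Yw$. On the inward leg $w\le p_Y$, and $p_Y$ is
decreasing. On the outward leg $w$ is itself decreasing. In both cases the
integral is at most $(Y-r)\max\{w(r),p_Y(r)\}$. Since also
$(Y-r)/p_Y(r)\le T(Y)$, we get
\[
|w(r)-p_Y(r)|\le2\gamma(Y-r)\le2\gamma T(Y)\,p_Y(r).
\]
Put $\eta_n=Y_n^{3/4}$, which tends to $0$. By \eqref{Tb},
$w=(1+O(\eta_n))p_{Y_n}$. For large $n$ it follows that
\begin{equation}\label{turn}
\sigma_n-\sigma_{n-1}=2T(Y_n)(1+O(\eta_n)),\qquad
\Delta_n=\gamma(J_n+J_{n+1})(1+O(\eta_n)).
\end{equation}
By \eqref{dJ}, $J_n-J_{n+1}=\overline T_n\Delta_n$, where $\overline T_n$ is the
mean of $T$ over $[Y_{n+1},Y_n]$ with respect to $dU$. As
$\overline T_n\le C\eta_n$, we obtain $J_{n+1}=(1+O(\eta_n))J_n$, and then
$\Delta_n=2\gamma J_n(1+O(\eta_n))$. Therefore
\[
L_n:=\log\frac{J_n}{J_{n+1}}=2\gamma\overline T_n(1+O(\eta_n)).
\]
Let $\omega_n$ be the oscillation of $T$ on $[Y_{n+1},Y_n]$. Comparing with
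\eqref{turn}, we find
\begin{equation}\label{tele}
\gamma(\sigma_n-\sigma_{n-1})-L_n=O(\omega_n)+O(\eta_nL_n).
\end{equation}
The series $\sum\omega_n$ converges by Lemma \ref{lem-JT}. By \eqref{Jb},
$\eta_n\le CJ_n^{3/5}\le CJ_{n+1}^{3/5}$ for large $n$. Thus
\[
\eta_nL_n\le C\int_{J_{n+1}}^{J_n}j^{-2/5}\,dj,
\]
which is also summable. Summing \eqref{tele} shows that
$\gamma\sigma_n+\log J_{n+1}$ converges, and this proves \eqref{I}. Finally,
$J_n\to0$ by \eqref{Jb}, so $\sigma_n\to\infty$.
\end{proof}

\section{Existence in the adapted coordinates}\label{sec-exist}

For $M\in\cK$, let $\cF M$ be the right-hand side of \eqref{mass}, computed with
the orbit of $M$. In this section we show that the solutions are exactly the
fixed points of $\cF$, and that a fixed point exists.

\begin{pro}\label{pro-cont}
The map $\cF$ sends $\cK$ into $\cK$ and is continuous in $L^1(0,1)$.
\end{pro}

\begin{proof}
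Clearly $\cF M$ is nondecreasing and at most $A$. The lower bounds are given by
Lemma \ref{lem-first}.

Let $M^j\to M$ in $\cK$. Then $U^j\to U$ locally uniformly on $(0,1]$, with
$|U^j|\le C/r$. Hence the integral in \eqref{stab} tends to $0$. By induction on
the legs, the energies $\cE^j$ converge uniformly and $Y_n^j\to Y_n$. For the
second statement we use that, on an outward leg, $\cE-U$ is strictly decreasing
and changes sign at $Y_n\in(0,1)$.

By \eqref{wlow}, the functions $\one_{(0,Y_n^j)}/w^j$ are uniformly integrable.
So, for each $r$, the time that a given leg spends below the radius $r$
converges. In particular $\sigma^j_n\to\sigma_n$. The times of a leg at which
$R<r$ form an interval with one endpoint at a zero of $R$. Hence the contribution
of each leg to $\cF M^j(r)$ converges.

The times $\tau>\sigma_n^j$ contribute at most $Ae^{-\nu\sigma_n^j}$. This tends
to $Ae^{-\nu\sigma_n}$ as $j\to\infty$, which is small for large $n$ by
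Proposition \ref{pro-area}. Thus $\cF M^j\to\cF M$ pointwise and boundedly.
\end{proof}

\begin{theo}\label{th-exist}
There is a solution in the sense of Definition \ref{def-sol}. For every solution
$(R,M)$, the profile $M$ belongs to $\cK$, the function $R$ is its orbit, and
Theorem \ref{th-main}\textnormal{(i)} holds with $s_n=e^{\sigma_n}$.
\end{theo}

\begin{proof}
Schauder's theorem gives $M\in\cK$ with $\cF M=M$. Its orbit $R$ takes each value
on a countable set, so $\cF M$ is continuous. Then $F$ is continuous, and $R$ is
$C^2$ away from its zeros. The remaining conditions follow from Propositions
\ref{pro-spiral} and \ref{pro-area}.

Conversely, let $(R,M)$ be a solution. Lemma \ref{lem-first}, with
$\widetilde M=M$, gives first $M\ge c_0r^{b+3/2}$ and then $M\in\cK$. So $F>0$,
and every critical point of $R$ with $R>0$ is a strict maximum. On each monotone
piece of $R$, the energy solves \eqref{in} or \eqref{out}. By Lemma \ref{lem-leg}
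and the continuity of $E$, the function $R$ follows the legs of the orbit one
after the other.

If $Y_{n+1}<r<Y_n$, the equation $R(\tau)=r$ has $2n+1$ roots, all of them simple,
and
\[
M'(r)=A\nu\sum_{R(\tau)=r}\frac{e^{-\nu\tau}}{|R'(\tau)|}.
\]
As $r\uparrow Y_n$ with $n\ge1$, the two roots in the $n$-th turn satisfy
$R'^2\sim2F(Y_n)(Y_n-r)$. The other terms stay bounded. This proves (i).
\end{proof}

\section{The averaged mass}\label{sec-av}

From now on $(R,M)$ is any solution. In this section we replace the spiral by a
smooth distribution in phase space and deduce the order of magnitude of $M$. Let
$M_n(r)$ be the contribution of the $n$-th turn to \eqref{mass}, and set
\begin{equation}\label{Mbar}
W=-U,\qquad\kappa=\frac{A\nu}{\gamma I^{2\alpha}},\qquad
\Mb(r)=\kappa\int_0^1J(Y)^{-\theta}\,T(r,Y)\,dU(Y).
\end{equation}
The integral is finite by \eqref{dJ}, since $\theta<1$. The function $\Mb$ is the
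mass profile of a phase-space density proportional to $J^{-\theta}$.

\subsection{From the spiral to its average}

\begin{pro}\label{pro-av}
As $N\to\infty$, uniformly in $0<r\le Y_N$,
\[
\sum_{j\ge N}M_j(r)=(1+o(1))\,\kappa\int_0^{Y_N}J(Y)^{-\theta}\,T(r,Y)\,dU(Y).
\]
\end{pro}

\begin{proof}
Let $\Mb_j(r)$ be the part of \eqref{Mbar} with $Y\in[Y_{j+1},Y_j]$. Choose
$n\ge N$ with $Y_{n+1}<r\le Y_n$. We distinguish three kinds of turns.

\smallskip\noindent$\bullet$ \emph{Turns $j>n$.} They lie below $r$. By
\eqref{dJ},
\[
\sum_{j>n}M_j(r)=Ae^{-\nu\sigma_n},\qquad
\sum_{j>n}\Mb_j(r)=\kappa\int_0^{J_{n+1}}y^{-\theta}\,dy
=A\Big(\frac{J_{n+1}}{I}\Big)^{2\alpha}.
\]
By Proposition \ref{pro-area}, the ratio of these two numbers is $1+o(1)$.

\smallskip\noindent$\bullet$ \emph{Turn $j=n$.} We have
\[
M_n(r)\le A(e^{-\nu\sigma_{n-1}}-e^{-\nu\sigma_n}),\qquad
\Mb_n(r)\le AI^{-2\alpha}(J_n^{2\alpha}-J_{n+1}^{2\alpha}).
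\]
Both are $o(e^{-\nu\sigma_n})$, so they are negligible compared with the previous
sums.

\smallskip\noindent$\bullet$ \emph{Turns $N\le j<n$.} For every $j\geq N$,
Proposition \ref{pro-area} shows that $e^{-\nu\tau}=(1+o(1))(J_j/I)^{2\alpha}$ on
the $j$-th turn, and that this turn spends a time $(2+o(1))T(r,Y_j)$ below $r$.
Hence
\[
M_j(r)=(1+o(1))\,\kappa J_j^{-\theta}\,T(r,Y_j)\cdot2\gamma J_j.
\]
Now $\Delta_j\sim2\gamma J_j\sim2\gamma J_{j+1}$, and $T(r,Y)$ is nonincreasing
in $Y$ for $Y\ge r$. For $N\le j<n$ we conclude that
\[
(1-o(1))M_j(r)\le\Mb_j(r)\le(1+o(1))M_{j+1}(r).
\]
All the error terms are uniform in $j\ge N$ and in $r$. Adding the three cases
gives the result.
\end{proof}

\begin{cor}\label{cor-av}
We have $W(r)\to\infty$ as $r\to0$. For every $\eta>0$ there is $C_\eta$ such
that, for all small $r$,
\begin{equation}\label{MMbar}
|M(r)-\Mb(r)|\le\eta\,\Mb(r)+C_\eta\frac{r}{\sqrt{W(r)}}.
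\end{equation}
\end{cor}

\begin{proof}
If $W$ were bounded, the speed on the first leg would be bounded. Then
$M(r)\ge cr$ and $F\ge c/r$, so $W$ would be unbounded after all.

Fix $N$ such that the relative error in Proposition \ref{pro-av} is at most
$\eta$, and let $r$ be so small that $W(r)\ge2W(Y_N)$. On the turns $j<N$ the
energy is at least $U(Y_N)$. Hence $w(z)^2\ge W(r)$ for $z\le r$. In the same
way, $p_Y(z)^2\ge W(r)$ for $z\le r$ and $Y\ge Y_N$. So the parts of $M$ and
$\Mb$ that are omitted in Proposition \ref{pro-av} are at most
$C_\eta r/\sqrt{W(r)}$.
\end{proof}

\subsection{Order of magnitude}

\begin{pro}\label{pro-order}
If $\mu>1$, then $M(r)\le Cr$. If $\mu<1$, then $cr^b\le M(r)\le Cr^b$.
\end{pro}

\begin{proof}
By \eqref{dJ} and \eqref{Tb},
$\Mb(r)\le C\int_0^1\min\{1,r/Y\}\,d(J^{2\alpha})$. We integrate by parts and use
\eqref{Jb} and \eqref{MMbar}. For all $r\in(0,1]$ this gives
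\begin{equation}\label{sub}
M(r)\le Cr+Cr\int_r^1\big(YM(Y)\big)^\alpha\,\frac{dY}{Y^2}.
\end{equation}
Let $\beta=\min\{1,b\}$ and $g(r)=\sup_{r\le z\le1}M(z)/z^\beta$, which is finite.
If $\mu>1$, then $\beta=1$ and $2\alpha>1$. If $\mu<1$, then $\beta=b<1$ and
$\alpha(1+b)=b$. In both cases \eqref{sub} yields
$M(r)\le Cr^\beta(1+g(r)^\alpha)$. Since $g$ is nonincreasing, we get
$g\le C(1+g^\alpha)$. As $\alpha<1$, the function $g$ is bounded.

Now let $\mu<1$ and $Y_{n+1}<r\le Y_n$. By \eqref{I} and \eqref{Jb},
\[
M(r)\ge Ae^{-\nu\sigma_n}\ge cJ(r)^{2\alpha}\ge c\big(rM(r/2)\big)^\alpha.
\]
So $H(r)=M(r)/r^b$ satisfies $H(r)\ge cH(r/2)^\alpha$, and we may take $c<1$.
Iteration gives
\[
H(r)\ge c^{1/(1-\alpha)}H(2^{-j}r)^{\alpha^j}
\ge c^{1/(1-\alpha)}\big(c_1(2^{-j}r)^{3/2}\big)^{\alpha^j}.
\]
The last factor tends to $1$ as $j\to\infty$.
\end{proof}

\section{The central cusp}\label{sec-cusp}

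In this section we prove parts (ii) and (iii) of Theorem \ref{th-main}. We write
$\ell=\log(1/r)$, so that
\begin{equation}\label{dW}
\frac{dW}{d\ell}=\frac{M(r)}r+kr^2.
\end{equation}

\subsection{The case \texorpdfstring{$\mu<1$}{mu<1}}

Here $0<\theta<1$ and $0<b<1$. Given a positive force $F$, define
\[
\Sigma_F(r,j)=J(r,Y),\qquad\text{where }Y\text{ is determined by }J(Y)=j.
\]
This is the part below the radius $r$ of the area enclosed by the energy level of
action $j$. The main observation is that it is monotone in the force.

\begin{lem}\label{lem-comp}
Let $0<F_1\le F_2\le Cz^{-2}$ on $(0,\delta]$, and let $J^{(1)},J^{(2)}$ be the
corresponding actions. If $0<j\le J^{(1)}(\delta)$, then
$\Sigma_{F_1}(r,j)\le\Sigma_{F_2}(r,j)$ for all $r$.
\end{lem}

\begin{proof}
Define $Z_i$ by $J^{(i)}(Z_i)=j$. Since $J^{(2)}\ge J^{(1)}$, we have
$Z_2\le Z_1\le\delta$. Let $p_i$ be the speed $p_{Z_i}$ for the force $F_i$. On
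$(0,Z_2)$, the function
\[
p_2(z)^2-p_1(z)^2=2\int_z^{Z_2}(F_2-F_1)-2\int_{Z_2}^{Z_1}F_1
\]
is nonincreasing, and for $z\ge Z_2$ we have $p_2=0\le p_1$. So $p_2-p_1$ changes
sign at most once, from positive to negative. Its total integral is zero, and
therefore $\int_0^r(p_2-p_1)\ge0$.
\end{proof}

\begin{pro}\label{pro-steep}
If $\mu<1$, then $M(r)\sim c_*r^b$ with $c_*=(\kappa\Gamma_\mu)^{1/(1-\alpha)}$,
where $\Gamma_\mu$ is given by \eqref{Gamma}.
\end{pro}

\begin{proof}
By Proposition \ref{pro-order} and \eqref{MMbar}, $M\sim\Mb$. Using \eqref{dJ},
we integrate by parts in \eqref{Mbar}:
\[
\Mb(r)=\kappa J(1)^{-\theta}J(r,1)
+\kappa\theta\int_0^{J(1)}\Sigma_F(r,j)\,j^{-\theta-1}\,dj.
\]
There is no boundary term at $j=0$, because $\Sigma_F(r,j)\le j$ and $\theta<1$.
Since $W(z)\le Cz^{b-1}$, we have
\[
\Sigma_F(r,j)\le J(r,1)=\int_0^r\sqrt{2W}\,dz\le Cr^{(1+b)/2}=o(r^b).
\]
Hence, for each fixed $j_0\in(0,J(1)]$,
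\begin{equation}\label{layer}
M(r)=\kappa\theta\int_0^{j_0}\Sigma_F(r,j)\,j^{-\theta-1}\,dj+o(r^b).
\end{equation}

Let $K^-$ and $K^+$ be the lower and upper limits of $M(r)/r^b$ as $r\to0$. By
Proposition \ref{pro-order}, $0<K^-\le K^+<\infty$. If $K>K^+$, then
$F(z)\le Kz^{b-2}$ on some interval $(0,\delta]$. We apply Lemma \ref{lem-comp}
in \eqref{layer}, with $j_0$ small, and then Proposition \ref{pro-power}. This
gives $K^+\le\kappa\Gamma_\mu K^\alpha$. In the same way, if $0<K<K^-$, then
$F(z)\ge Kz^{b-2}$ near $0$, and $K^-\ge\kappa\Gamma_\mu K^\alpha$. Letting
$K\to K^\pm$, we find
\[
(K^+)^{1-\alpha}\le\kappa\Gamma_\mu\le(K^-)^{1-\alpha}.
\]
Therefore $K^+=K^-=c_*$.
\end{proof}

\subsection{The case \texorpdfstring{$\mu=1$}{mu=1}}

\begin{pro}\label{pro-crit}
If $\mu=1$, then $M(r)\sim c_*r\log(1/r)$ with $c_*=\kappa^2=(A/I)^2$.
\end{pro}

\begin{proof}
Here $\theta=k=0$, so \eqref{dJ} gives
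\[
\Mb(r)=\kappa J(r,1)=\kappa\int_0^r\sqrt{2W(z)}\,dz\ge\kappa r\sqrt{2W(r)}.
\]
Thus $M\sim\Mb$ by Corollary \ref{cor-av}. For $z<r$ we have
$W(z)\le W(r)+M(r)/z$, and so
\[
\sqrt{2W(r)}\le\frac{\Mb(r)}{\kappa r}\le\sqrt{2W(r)}+2\sqrt{\frac{2M(r)}r}.
\]
Since $W\to\infty$, this implies first that $M/r\le C\sqrt W$ for small $r$, and
then that $M/r\sim\kappa\sqrt{2W}$. By \eqref{dW},
$\frac d{d\ell}\sqrt{2W}\to\kappa$. Hence $\sqrt{2W}\sim\kappa\ell$ and
$M/r\sim\kappa^2\ell$.
\end{proof}

\subsection{The case \texorpdfstring{$\mu>1$}{mu>1}}

Here $\theta<0$, and the outer turns dominate. The relevant quantity is the total
mass flux into and out of the center,
\[
\Phi=2A\nu\sum_{n\ge0}e^{-\nu\sigma_n}.
\]

\begin{pro}\label{pro-flat}
If $\mu>1$, then $\Phi<\infty$ and $M(r)\sim c_*r(\log(1/r))^{-1/3}$ with
$c_*=(\Phi^2/3)^{1/3}$.
\end{pro}

\begin{proof}
By Proposition \ref{pro-order}, $F(z)\le C/z$ and $J(Y)\le CY$. Therefore
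\begin{equation}\label{flux}
\int_0^1J^{-\theta}\,dU\le C\int_0^1Y^{|\theta|-1}\,dY<\infty.
\end{equation}
By Proposition \ref{pro-area}, $e^{-\nu\sigma_n}$ is comparable to
$\int_{Y_{n+1}}^{Y_n}J^{-\theta}\,dU$. Hence $\Phi<\infty$. We claim that
\begin{equation}\label{claim}
M(r)\sim\frac{\Phi\,r}{\sqrt{2W(r)}}.
\end{equation}
Fix a large $N$.

\smallskip\noindent$\bullet$ \emph{Turns $n<N$.} For $0<x<1$ we have
$0\le W(rx)-W(r)\le C\log(1/x)$, and $W(r)\to\infty$. On a fixed leg $\cE$ is
bounded, so dominated convergence gives
\[
\int_0^r\frac{dz}{w}=r\int_0^1\frac{dx}{\sqrt{2(\cE(rx)+W(rx))}}
\sim\frac r{\sqrt{2W(r)}}.
\]
The weight $e^{-\nu\tau}$ on this part of the leg tends to its value at the
adjacent zero of $R$. Thus
\[
\sum_{n<N}M_n(r)\sim\frac{\Phi_N\,r}{\sqrt{2W(r)}},\qquad
\Phi_N=2A\nu\sum_{n<N-1}e^{-\nu\sigma_n}+A\nu e^{-\nu\sigma_{N-1}}.
\]

\smallskip\noindent$\bullet$ \emph{Turns $n\ge N$.} Define $Z=Z(r)>r$ by
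$W(Z)=W(r)/2$. Since $W(Z)\le C\log(1/Z)$, we have $Z\le e^{-cW(r)}$. For
$Y\ge Z$ we use $T(r,Y)\le r/\sqrt{W(r)}$, and for $Y\le Z$ we use \eqref{Tb}.
Proposition \ref{pro-av} then gives, for small $r$,
\[
\sum_{n\ge N}M_n(r)\le\frac{2\kappa r}{\sqrt{W(r)}}\int_0^{Y_N}J^{-\theta}\,dU
+Cr\int_0^Z\frac{d(J^{2\alpha})}Y.
\]
We have $J\le CY$ and $2\alpha>1$. After an integration by parts, the last term
is at most $CrZ^{2\alpha-1}=o(r/\sqrt{W(r)})$.

\smallskip
Let $r\to0$ and then $N\to\infty$. Since $\Phi_N\to\Phi$, and by \eqref{flux},
we obtain \eqref{claim}. As $W\le C\ell$, the term $kr^2$ in \eqref{dW} is
negligible, and $\frac d{d\ell}(2W)^{3/2}\to3\Phi$. Hence
$\sqrt{2W}\sim(3\Phi\ell)^{1/3}$, and \eqref{claim} gives the result.
\end{proof}

\subsection{Amplitude of the oscillations}

\begin{proof}[Proof of Theorem \ref{th-main}]
Existence and (i) are contained in Theorem \ref{th-exist}. Part (ii) follows from
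Propositions \ref{pro-steep}, \ref{pro-crit} and \ref{pro-flat}. It remains to
prove (iii). Since $\sigma_n-\sigma_{n-1}\to0$, the maximum of $\lambda$ on
$[s_{n-1},s_n]$ is asymptotic to $s_n^\mu Y_n$. By \eqref{I},
$J(Y_n)\sim Is_n^{-\gamma}$.

If $\mu<1$, then $F(z)\sim c_*z^{b-2}$. By \eqref{Jpower},
$J(Y)\sim CY^{(1+b)/2}=CY^{\gamma/\mu}$. So $s_n^\mu Y_n$ has a positive finite
limit.

If $\mu\ge1$, then $F(z)\sim g(z)/z$ with $g(z)=c_*(\log(1/z))^d$, where $d=1$ or
$d=-1/3$. For $0<x<1$, the ratio $p_Y(Yx)^2/g(Y)$ tends to $2\log(1/x)$ as
$Y\to0$, and it is bounded by $C(1+\log(1/x))^2$. By dominated convergence,
$J(Y)\sim Y\sqrt{\pi g(Y)/2}$. Hence $\log(1/Y_n)\sim\gamma\log s_n$, and
\[
s_n^\mu Y_n\sim\Lambda\,s_n^{\mu-\gamma}(\log s_n)^{-d/2}
\]
for some $\Lambda\in(0,\infty)$. Since $\mu-\gamma=1-\mu$, this is (iii).
\end{proof}

\section{Recovering the solution in the original coordinates}\label{sec-phys}

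In this section we attach the outer Kepler orbits to the profile and check the
Vlasov--Poisson system.

\subsection{The initial data}

We extend $\lambda$ to $0\le s\le1$ by solving $\lambda''=-A/\lambda^2$ backwards
from $s=1$. There are two kinds of data.

\smallskip\noindent\emph{Cosmological data.} In case (C), the fall from rest at
$\lambda=1$ takes the time $\frac\pi2(2A)^{-1/2}=1$, so $\lambda(0)=0$. All the
shells leave the origin at $t=0$. The one that encloses the mass $m=Aa^\nu$ has
energy $-Aa^{2\mu-2}$, a negative constant times $m^{2/3-\epsilon}$. This is the
datum of \cite{FG,Be}. Since
\[
(\lambda^{3/2})''=\tfrac32\lambda^{-1/2}\big(\tfrac12\lambda'^2-A/\lambda\big)<0,
\]
we have $s\lambda'\le\frac23\lambda$.

\smallskip\noindent\emph{Power-law clouds.} Let $\mu\ge1$. Take the initial
density $c|x|^{-2/\mu}$ and the radial velocity $-u|x|^{1-1/\mu}$, with $c>0$ and
$u\ge0$. Let $x_1(t)$ be the Kepler orbit of the shell that starts at radius $1$,
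and let $m_1$ be the mass that it encloses. Choose $t_0>0$ so small that
$h:=-t_0x_1'(t_0)/x_1(t_0)<\nu$, and put $A=m_1t_0^2/x_1(t_0)^3$. Then (P) holds,
and $\lambda(s)=x_1(t_0s)/x_1(t_0)$ is nonincreasing on $[0,1]$. The orbits
$a^\mu\lambda(t/a)$, with masses $Aa^\nu$, give the prescribed cloud once lengths
are multiplied by $L=x_1(t_0)t_0^{-\mu}$ and masses by $L^3$. This scaling is a
symmetry of \eqref{Newton}, so we assume $L=1$.

\smallskip
For both kinds of data, $s^{-\mu}\lambda(s)$ decreases strictly from $+\infty$ to
$1$ on $(0,1]$. We extend $M$ to $r>1$ by $M(s^{-\mu}\lambda(s))=As^{-\nu}$. Then
\eqref{FG1} holds for all $s>0$ away from the zeros of $\lambda$. Also,
\eqref{FG2} holds for all $r>0$ if the integral is taken over $(0,\infty)$.

\subsection{Solution in the physical variables}

Let $X(t,a)=a^\mu\lambda(t/a)$. We define $f(t)$ as the image of the measure
$d(Aa^\nu)\otimes\frac{d\omega}{4\pi}$ on $(0,\infty)\times\mathbb S^2$ under the
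map
\[
(a,\omega)\mapsto\big(X(t,a)\,\omega,\ \partial_tX(t,a)\,\omega\big).
\]
For each $t$, this map is defined except for countably many $a$.

\begin{theo}\label{th-phys}
For the cosmological data with $0<\epsilon\le1$, and for every power-law cloud
with $\mu\ge1$, there is a global self-similar solution of \eqref{Newton} in which
each shell starts on its prescribed Kepler orbit and crosses the center with no
loss of energy. It has no point mass, and for each $t>0$, as $x\to0$,
\[
m(t,x)\sim
\begin{cases}
c_*\,x^{3-2/\mu},&\mu<1,\\
c_*\,x\log(1/x),&\mu=1,\\
c_*\,t^{2\mu-2}\,x\,(\log(1/x))^{-1/3},&\mu>1.
\end{cases}
\]
The measure $f$ solves \eqref{VP} in the sense of distributions on $\{x\ne0\}$.
If $\mu>1$, it does so on the whole phase space.
\end{theo}

\begin{proof}
The substitution $s=t/a$ gives
\[
m(t,x)=\int_0^\infty\one_{\{X(t,a)<x\}}\,d(Aa^\nu)=t^\nu M(x/t^\mu).
\]
Since $\nu-2\mu=\mu-2$, equation \eqref{FG1} is exactly \eqref{Newton}. The
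asymptotics follow from Theorem \ref{th-main}. As $m(t,0^+)=0$, the field
$\nabla\phi=m(t,|x|)\,x/|x|^3$ satisfies $\Delta\phi=4\pi\rho$ on $\R^3$.

Let $\psi\in C_c^\infty((0,\infty)\times\R^3\times\R^3)$. Because $W\to\infty$,
the speed $|\partial_tX|$ tends to infinity at each passage through the center.
So $t\mapsto\psi(t,X\omega,\partial_tX\omega)$ vanishes near these times and is
$C^1$ with compact support. Its derivative is
$\partial_t\psi+v\cdot\nabla_x\psi-\nabla\phi\cdot\nabla_v\psi$, evaluated on the
trajectory, and it has integral zero.

Integration in $(a,\omega)$ gives the weak form of \eqref{VP}, provided that the
integral converges absolutely. Only a bounded set of labels meets the support of
$\psi$. So only the force term needs attention, and it is bounded if the support
avoids $x=0$.

Now let $\mu>1$, and let $\psi$ be supported in $\{t\le t_1,\ |v|\le v_1\}$.
Between two passages through the center $\partial_tX$ is decreasing. Hence each
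such interval contributes at most $2v_1$ to
$\int|\partial_t^2X|\,\one_{\{|\partial_tX|\le v_1\}}\,dt$. The number of
passages before the time $t_1$, integrated over the labels, is
\[
\int_0^\infty\#\{n:as_n\le t_1\}\,d(Aa^\nu)=At_1^\nu\sum_{n\geq0}s_n^{-\nu}.
\]
This is finite by Proposition \ref{pro-flat}.
\end{proof}

\begin{rem}
If $\mu\le1$, the proof still gives the weak formulation for test functions that
do not vanish near $x=0$, as an iterated integral taken first along each
trajectory. We do not claim absolute convergence in that case.
\end{rem}

\appendix

\section{Power-law forces}\label{ap-power}

Here we compute the averaged mass for an exact power law. Let $2/3<\mu<1$ and
$q=1-b\in(0,1)$, and set
\begin{equation}\label{Gamma}
B_q=\int_0^1\sqrt{x^{-q}-1}\,dx,\qquad
\Gamma_\mu=\frac{\pi}{2^{3/2}\,b\,q^\alpha\,(\sqrt2B_q)^\theta}.
\end{equation}

\begin{pro}\label{pro-power}
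Let $F_K(z)=Kz^{b-2}$ on $(0,\infty)$, with $K>0$. Its action is
\begin{equation}\label{Jpower}
J(Y)=\sqrt{2K/q}\;B_q\,Y^{(1+b)/2}.
\end{equation}
For every $j_0>0$, as $r\to0$,
\[
\theta\int_0^{j_0}\Sigma_{F_K}(r,j)\,j^{-\theta-1}\,dj
=\Gamma_\mu K^\alpha r^b+O(r^{(1+b)/2}).
\]
\end{pro}

\begin{proof}
Put $K'=K/q$. The potential is $-K'z^{-q}$, and scaling gives \eqref{Jpower}.
Moreover,
\[
\Sigma_{F_K}(r,j)\le\int_0^r\sqrt{2K'z^{-q}}\,dz=O(r^{(1+b)/2}),
\]
so it is enough to compute the integral over $(0,\infty)$.

We use the depth $y=K'Y^{-q}$ as the variable. Since
$\theta(\frac1q-\frac12)=\frac12$, formula \eqref{Jpower} gives
\[
J^{-\theta}=(\sqrt2B_q)^{-\theta}\,K'^{-(1+\theta)/2}\,y^{1/2}.
\]
This is the square-root law of \cite{HW}. An integration by parts and Fubini's
theorem give
\[
\theta\int_0^\infty\Sigma_{F_K}(r,j)\,j^{-\theta-1}\,dj
=\int_0^r\int_0^{K'z^{-q}}\frac{J^{-\theta}\,dy}{\sqrt{2(K'z^{-q}-y)}}\,dz.
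\]
The inner integral equals
$2^{-3/2}\pi(\sqrt2B_q)^{-\theta}K'^{\alpha}z^{b-1}$. Integrating in $z$ gives
$\Gamma_\mu K^\alpha r^b$.
\end{proof}

\end{document}
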